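# A Dimension-Agnostic Conditional Bootstrap for Instrumental Variable Regressions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Anderson-Rubin (AR) test can be bootstrapped so that its size is correct for any number of instrumental variables (IVs). However, it ignores the first stage, and its relative efficiency tends to zero as that number grows. The score and conditional likelihood ratio (CLR) tests avoid this loss but need conditional critical values. We construct a wild bootstrap that supplies them. It updates the multipliers by Gibbs steps along randomly split instruments and requires no model for the heteroskedasticity. For any fixed number of steps, the resulting tests have exact asymptotic size under leverage conditions, whether the number of IVs is fixed, diverging, or larger than the sample size, and for any ridge penalty and identification strength. As the number of steps grows, the bootstrap reproduces Moreira's conditional distribution at a dimension-free rate, as well as its heteroskedastic counterparts for few IVs, many IVs, and the mixed regime between them.

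## 1 Introduction

Applied IV studies use anywhere from one instrument to thousands, and the instruments are often weak. Most identification-robust tests are justified for only part of this range. Lim, Wang, and Zhang (2024b, henceforth LWZ) removed this restriction for the AR test. Their bootstrap is valid for any number $K$ of IVs, whether the ridge-regularized statistic is asymptotically weighted chi-squared, normal, or a mixture of the two.

The AR test does not use the first stage, and the cost grows with $K$. When the concentration parameter $\mathbb C$ is large relative to $\sqrt K$, the unregularized AR test detects deviations of order $K^{1/4}/\mathbb C^{1/2}$. A score test detects deviations of order $(K+\mathbb C)^{1/2}/\mathbb C$. The ratio of the two diverges with $K$.

The null distribution of a statistic that uses the first stage depends on that first stage. Moreira (2003) removes the dependence by conditioning on the part of the regressor that is orthogonal to the structural error. Under heteroskedasticity, this requires the slope of the first-stage error on the structural error, which is a separate unknown for each observation. LWZ point to this obstacle in explaining why existing score tests are not dimension-agnostic without further structure.

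This paper shows that the slopes need not be estimated. First, we introduce a wild bootstrap whose samples are asymptotically exchangeable with the data. It gives exact asymptotic size to a class of tests that includes AR, score, and CLR, with no restriction on $K$ or on the spectrum of the weight matrix. Second, when the slope is constant, the bootstrap distribution approaches Moreira's conditional distribution at a rate free of $K$. Third, under general heteroskedasticity it approaches the conditional distribution of the limiting Gaussian model in each of LWZ's three regimes, without being told which applies. Fourth, under identification our CLR test attains the local power of the two-sided score test, including against alternatives where the power of the AR test equals its size.

**Relation to the literature:** For fixed $K$, Kleibergen (2005) and Andrews and Mikusheva (2016) extend conditional inference to general covariance structures. Andrews and Stock (2007) and Ayyar, Matsushita, and Otsu (2022) study the CLR test with growing $K$ and homoskedastic errors. The heteroskedasticity-robust score and combination tests of Matsushita and Otsu (2024) and Lim, Wang, and Zhang (2024a) require $K\to\infty$. Without regularization one could switch between a fixed-$K$ and a many-$K$ test at a slowly diverging cutoff. Neither is designed for the mixed regime that regularization creates.

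The closest work besides LWZ is Navjeevan (2023), whose score test allows any $K$ but needs a consistent estimator of the slope function, obtained under sparsity. Antoine and Lavergne (2023) estimate the conditional covariance nonparametrically, and Boot and Ligtenberg (2023) assume reflection invariance. We need none of these conditions.

Our construction borrows several ideas. Split-sample instruments go back to Angrist and Krueger (1995). Exchangeable sampling from a reversible chain is due to Besag and Clifford (1989), and Barber and Janson (2022) use approximately exchangeable copies in parametric models. The proofs use Lindeberg's method (Chatterjee, 2006), the Gaussian Stein equation (Nourdin and Peccati, 2012), and a duality bound of the kind used by Kipnis and Varadhan (1986). The separation of dominant eigenvalues in Section 4.2 follows Kline, Saggio, and Sølvsten (2020).

**Structure of the paper:** Section 2 describes the procedure and Section 3 establishes its size. Section 4 identifies the bootstrap distribution and Section 5 derives power. Proofs are in the Appendix.

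**Notations:** We write $\|\cdot\|$, $\|\cdot\|_{op}$, and $\|\cdot\|_F$ for the Euclidean, operator, and Frobenius norms, $\|\cdot\|_p$ for the $L^p$ norm of a random quantity, and $\circ$ for the entrywise product. Constants hidden in $\lesssim$ do not depend on $n$.

## 2 Setup and Testing Procedure

### 2.1 Setup

Consider
$$\tilde Y=\tilde X\beta+W\Gamma+e,\qquad \tilde X=\tilde\Pi+v,$$
with $n$ observations, mean-zero errors, and a fixed number $d-1$ of endogenous regressors. The controls $W$ and the $K$ instruments are non-random. The first stage $\tilde\Pi$ need not be linear in them. We test $H_0:\beta=\beta_0$.

Let $P_W$ be the projection on $W$ and $M_W=I_n-P_W$. Let $\Pi=M_W\tilde\Pi$ have columns $\Pi_2,\dots,\Pi_d$, and put $\Pi_1=0$. Define the $n\times d$ matrices
$$x=[\,e+(\Pi+v)(\beta-\beta_0),\ \Pi+v\,],\qquad \hat x=M_W[\,\tilde Y-\tilde X\beta_0,\ \tilde X\,]=M_Wx .$$
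Only $\hat x$ is observed. We write $x_a$ for column $a$ of $x$ and $\Sigma_i$ for the covariance matrix of row $i$. The mean of $x_1$ is $\mu=\Pi(\beta-\beta_0)$, which vanishes under the null.

### 2.2 Test Statistic

Let $A$ be any non-random symmetric matrix with
$$A_{ii}=0\ \text{ for all } i,\qquad AW=0,\qquad \|A\|_F=1 .$$
The leading example starts from the partialled-out instruments $Z$ and $P_\lambda=Z(Z^\top Z+\lambda I_K)^{-1}Z^\top$. Following Chao, Swanson, and Woutersen (2023), take $A$ proportional to $P_\lambda-M_W\,\mathrm{diag}(b)\,M_W$, where $(M_W\circ M_W)b$ equals the diagonal of $P_\lambda$. Then $\hat x_1^\top A\hat x_1$ is the LWZ statistic up to scale.

Let $\hat\sigma_1^2=\|\hat x_1\|^2/n$. For $a\ge2$, let $\hat\rho_a$ and $\hat\sigma_a^2$ be the slope and mean squared residual from regressing $\hat x_a$ on $\hat x_1$. These are computed once. For a sample $x^*$, original or bootstrapped, put
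$$S=x_1^*/\hat\sigma_1,\qquad T_a=(x_a^*-\hat\rho_ax_1^*)/\hat\sigma_a,\qquad \hat s_a=(1+\|AT_a\|^2)^{1/2},$$
$$Q_1=S^\top AS,\qquad Q_a=\frac{S^\top AT_a}{\hat s_a},\qquad \kappa_{ab}=\frac{T_a^\top AT_b}{\max(\hat s_a,\hat s_b)},\qquad \iota_a=\frac1{\hat s_a}\qquad(a,b\ge2).$$
The test statistic is any real function $f(Q,\kappa,\iota)$ that is continuous when the entries of $Q$, $\kappa$, and $\iota$ range over $\mathbb R$, $[-\infty,\infty]$, and $[0,1]$.

For $d=2$, the AR statistic is $Q_1$ and the score statistic is $Q_2^2$. Moreira's likelihood ratio, computed with $A$ and divided by $\hat s_2$, is
$$\ell=\tfrac12\Big\{\iota Q_1-\kappa+\sqrt{(\iota Q_1-\kappa)^2+4Q_2^2}\Big\}.$$
We use $f_{CLR}=(1+\kappa^+)(\ell-\kappa^-)$, where $\kappa^\pm$ are the positive and negative parts. Given $T_2$, this is an increasing transformation of the likelihood ratio. It extends continuously to $Q_2^2$ at $\kappa=\infty$ and to $\iota Q_1$ at $\kappa=-\infty$.

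### 2.3 Bootstrap Critical Value

A multiplier vector $\eta\in\mathbb R^n$ defines the sample $\mathrm{diag}(\eta)\hat x$. One *step* updates $\eta$ using fresh independent draws.

1. Form a set $\mathcal I$ by including each observation with probability $1/2$. Let $C_{ij}=A_{ij}1\{i\in\mathcal I,\ j\notin\mathcal I\}$.
2. Draw $c$ uniformly from $\{0,\dots,d\}$. If $c\ge1$, let $h=C(\eta\circ\hat x_c)$. If $c=0$, let $h=C\xi$ with $\xi\sim N(0,I_n)$.
3. Let $u=\hat x_1\circ h/\|\hat x_1\circ h\|$, draw $\gamma\sim N(0,1)$, and set
$$\eta\leftarrow\eta+(\gamma-u^\top\eta)\,u .$$

If $\hat x_1\circ h=0$, the step does nothing. Thus a step builds an instrument for one half of the sample from the other half, and replaces its standardized score by a normal draw.

Fix $m\ge1$, an integer $B$ such that $\alpha(B+1)$ is an integer, and an arbitrarily small $\epsilon>0$. Starting from $\eta^0=(1,\dots,1)^\top$, run $m$ steps to obtain $\eta^\circ$. From $\eta^\circ$, run $B$ independent sequences of $m$ steps to obtain $\eta^1,\dots,\eta^B$.

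Let $\hat x^j=\mathrm{diag}(\eta^j)\hat x$. Let $f_j$ be the statistic computed from $\hat x^j$, plus an independent uniform draw from $[0,\epsilon]$ that breaks ties. We reject when
$$1+\#\{j\ge1:f_j\ge f_0\}\le\alpha(B+1). \tag{2.1}$$

## 3 Strong Approximation and Asymptotic Size

Define $\pi_i=\sum_jA_{ij}^2$, $s_a=(1+\|A\Pi_a\|^2)^{1/2}$, and $s_{ab}=\max(s_a,s_b)$. Note that $s_1=1$. The design and the data distribution may change with $n$.

**Assumption 1.**

1. The rows of $x$ are independent. There are constants $0<\underline c<\bar c<\infty$ such that $\mathbb Ex_{ia}^8\le\bar c$ and $\Sigma_i\succeq\underline cI_d$.
2. $\max_iP_{W,ii}\to0$ and $\max_i\pi_i\to0$.
3. $\max_i|(A\Pi_a)_i|/s_a\to0$ for each $a$.

Part 2 permits $o(n)$ controls. Its second half is the counterpart of LWZ's low-influence condition, with no rate attached. Part 3 has no counterpart for the AR test. It is the Lindeberg condition for the score, and says that no observation dominates the fitted first stage. It holds if $\|\Pi_a\|^2\max_i\pi_i\to0$. Writing $A=\tilde A/\|\tilde A\|_F$, it also holds if $\tilde A\Pi_a$ has bounded entries and $\|\tilde A\|_F+\|\tilde A\Pi_a\|\to\infty$.

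For $d=2$, we call a sequence of alternatives *local* if $\max_i|\mu_i|\to0$ and one of the following holds:

- **(L1)** $\|\mu\|=O(1)$;
- **(L2)** $\|A\|_{op}\to0$, $\|A\mu\|\to0$, $\mu^\top A\mu=O(1)$, and $\mu^\top A\Pi_2=O(s_2)$.

These cover the usual alternatives with few and with many IVs, respectively. Both allow a fixed $\beta-\beta_0$ under weak identification.

To proceed, let $D_a=\mathrm{diag}(\Sigma_{1,1a},\dots,\Sigma_{n,1a})$. Consider the infeasible step that takes $h=Cx_c$, or $h=C\xi$ if $c=0$, and sets
$$x_a\leftarrow x_a+\theta D_ah\quad\text{for all }a,\qquad \theta=\frac{\gamma}{\sqrt g}-\frac{h^\top x_1}{g},\qquad g=h^\top D_1h, \tag{3.1}$$
with no change if $g=0$. Positive rescaling of $h$ does not affect the step. The bootstrap is exactly (3.1), started from $\hat x$, with $D_a$ replaced by $\hat D_a=\mathrm{diag}(\hat x_1\circ\hat x_a)$. The *Gaussian chain* is (3.1) started from independent Gaussian rows with the same means and covariances as those of $x$.

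**Lemma 3.1.** *Under the null, the transition operator $\mathcal K$ of the Gaussian chain is an average of conditional expectation operators $\mathcal K_\omega$, indexed by $\omega=(\mathcal I,c,\xi)$. The $B+1$ samples of the Gaussian chain are exchangeable.*

*Proof.* Condition on $\omega$ and on the rows outside $\mathcal I$. Then $h$ is fixed and supported on $\mathcal I$. The variable $t=h^\top x_1/\sqrt g$ is standard normal, and $\mathrm{Cov}(x_a,t)=D_ah/\sqrt g$. So $t$ is independent of the residuals $x_a-tD_ah/\sqrt g$. Step (3.1) keeps these residuals and redraws $t$, which proves the first claim. Hence $\mathcal K^m$ is reversible. Given the state after the first $m$ steps, the $B+1$ samples are therefore i.i.d. ∎

Although $\hat D_a$ is not consistent for $D_a$, the two chains agree on everything the test uses. To state this, append all the noise vectors $\xi$ to $x$ and $\hat x$ as extra columns, with $\Pi_a=0$, $s_a=1$, and $D_a=\hat D_a=0$. Let $\mathcal C$ consist of $A$, the $m(B+1)$ split matrices, and their transposes. The *summary* $V(x)$ lists, for all $C\in\mathcal C$ and all columns $a,b$,
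$$\frac{C\Pi_a}{s_a},\qquad y_{C,a}=C(x_a-\Pi_a),\qquad q_{C,ab}=\frac{x_a^\top Cx_b-\Pi_a^\top C\Pi_b}{s_{ab}} .$$
The *path* of a chain lists the summaries of all its states. A sequence of functions is *regular* if it is uniformly bounded and its first three derivatives are bounded on every ball of fixed radius about the origin, uniformly in $n$.

**Theorem 3.1.** *Suppose Assumption 1 holds, under the null or a local alternative. For fixed $m$ and $B$, the norms of both paths are $O_P(1)$, and for every regular $\Psi$,*
$$\mathbb E\Psi(\text{bootstrap path})-\mathbb E\Psi(\text{Gaussian path})\to0 .$$

**Theorem 3.2.** *Suppose Assumption 1 and the null hold. For every statistic $f$ and all fixed $m$, $B$, and $\epsilon$, the rejection probability of test (2.1) converges to $\alpha$.*

**Remark 3.1.** Theorem 3.2 holds along every sequence satisfying Assumption 1, so it is uniform over $K$, $\lambda$, and identification strength within that assumption. No tuning parameter has to diverge or vanish. Asymptotically, $m$ affects only power.

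**Remark 3.2.** Apart from partialling out, the proof does not use linearity. In a nonlinear conditional moment model without controls, $x_1$ can be the residual at the null value. The other columns can be its derivatives, or its values at finitely many other parameters.

## 4 Approximation of the Bootstrap Distribution

From now on $d=2$, $\Pi=\Pi_2$, and $s=s_2$. We write $\mathbb E^*$ for expectation given the data and $\eta^\circ$. The function $\varphi$ is bounded with three bounded derivatives.

### 4.1 The Case with a Constant Slope

Suppose that $\Sigma_{i,12}=\rho\,\Sigma_{i,11}$ for all $i$. This includes homoskedasticity and multiplicative heteroskedasticity. Let $T(x)=x_2-\rho x_1$ and
$$\mathcal Z(x)=\big(x_1^\top Ax_1,\ x_1^\top AT(x)/s\big).$$
Moreira's conditional distribution redraws $x_1$ and holds $T(x)$ fixed. Under it, $\varphi(\mathcal Z)$ has mean
$$\bar\varphi(x)=\mathbb E_N\,\varphi\big(N^\top AN,\ N^\top AT(x)/s\big),\qquad N\sim N(0,D_1).$$

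**Theorem 4.1.** *Suppose Assumption 1 holds and the slope is constant. Under the null or a local alternative,*
$$\limsup_{n\to\infty}\mathbb E\big[\{\mathbb E^*\varphi(\mathcal Z(\hat x^1))-\bar\varphi(\hat x)\}^2\big]\le c_\varphi\,m^{-1/2}.$$
*The constant depends only on $\varphi$, $\underline c$, $\bar c$, and the bounds in (L1) or (L2). If $\varphi$ depends only on its first argument, the slope need not be constant.*

**Remark 4.1.** The bound involves neither $K$ nor the eigenvalues of $A$. By the last sentence of the theorem, the choice $f=Q_1$ recovers the null distribution that LWZ use for the AR test.

### 4.2 The Case with General Heteroskedasticity

**Assumption 2.** $A=U\Lambda U^\top+A_\perp$, where $U$ consists of a fixed number $k\ge0$ of orthonormal eigenvectors of $A$, their eigenvalues $\Lambda$ are bounded away from zero, and $\|A_\perp\|_{op}\to0$.

The normal regime is $k=0$. The weighted chi-squared regime has $\|A_\perp\|_F\to0$. In the mixed regime both parts matter.

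Let $e_{ab}$ be the null mean of $x_a^\top A_\perp x_b$. The matrix $x^\top Ax$ is a function of $Y(x)=(Y_0,Y_1)$, where
$$Y_0=\Big(U^\top x_1,\ x_1^\top A_\perp x_1-e_{11},\ \frac{x_1^\top A_\perp x_2-e_{12}}s\Big),\qquad Y_1=\Big(U^\top(x_2-\Pi),\ \frac{x_2^\top A_\perp x_2-e_{22}}s\Big).$$
The centering of $Y_0$ does not involve $\Pi$. The centering of $Y_1$ does, and is the nuisance parameter.

Passing to a subsequence, let the covariance of $Y$ under the Gaussian null converge to $\mathcal V$. Let $\mathcal V_{\cdot0}$ and $\mathcal V_{00}$ be the limits of $\mathrm{Cov}(Y,Y_0)$ and $\mathrm{Var}(Y_0)$. With $^+$ denoting the Moore-Penrose inverse, put
$$H=\mathcal V_{\cdot0}\mathcal V_{00}^+,\qquad R(x)=Y(x)-HY_0(x).$$
In the Gaussian shift model with covariance $\mathcal V$, conditional inference holds $R$ fixed and redraws $Y_0$. Accordingly, let
$$\tilde\varphi(x)=\mathbb E_N\,\varphi(R(x)+HN),\qquad N\sim N(0,\mathcal V_{00}).$$

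**Theorem 4.2.** *Suppose Assumptions 1 and 2 hold. Under the null or a local alternative, there is a constant $c_\varphi$, free of $m$, such that*
$$\limsup_{n\to\infty}\mathbb E\big[\{\mathbb E^*\varphi(Y(\hat x^1))-\tilde\varphi(\hat x)\}^2\big]\le c_\varphi\,m^{-1/2}.$$

**Remark 4.2.** When $A_\perp$ is negligible, $R$ is, up to centering, the decorrelated first stage of Kleibergen (2005). When $k=0$, it is the conditioning statistic of Lim, Wang, and Zhang (2024a). The bootstrap reproduces both conditional distributions, and the one for the mixed regime, without computing $k$, $U$, or $\mathcal V$.

## 5 Asymptotic Power

Let $\bar\rho=\sum_i\Sigma_{i,12}/\sum_i\Sigma_{i,11}$ and
$$L(x)=x_1^\top A(x_2-\bar\rho x_1)/s .$$
Let $\sigma_L^2$ be the null variance of $L$. It is bounded, and it is bounded away from zero by (F.3).

We work along sequences for which $1/s$, $\sigma_L$, $\mathbb Ex^\top x/n$, and $\mathbb E\|A(x_2-\bar\rho x_1)\|^2/s^2$ converge, as does $U^\top A\Pi/s$ under Assumption 2. We also let $\Pi^\top A\Pi/s$ converge in $[-\infty,\infty]$. Every sequence has such a subsequence.

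For a constant slope, the *oracle test* is (2.1) with the bootstrap samples replaced by independent draws from Moreira's conditional distribution. It uses the true $D_1$ and $\rho$.

**Theorem 5.1.** *Under the conditions of Theorem 4.1, for every statistic $f$,*
$$\lim_{m\to\infty}\limsup_{n\to\infty}\big|\mathbb P(\text{test (2.1) rejects})-\mathbb P(\text{oracle test rejects})\big|=0 .$$

**Theorem 5.2.** *Suppose Assumptions 1 and 2 hold, $\Pi^\top A\Pi/s\to\infty$, and $\|A\|_{op}/s\to0$. Consider a local alternative with*
$$(\beta-\beta_0)\,\Pi^\top A\Pi/(s\sigma_L)\to\tau .$$
*For $f=f_{CLR}$, the quantity*
$$\limsup_{n\to\infty}\big|\mathbb P(\text{test (2.1) rejects})-\mathbb P(|N(\tau,1)|>z_{1-\alpha/2})\big|$$
*tends to zero as $m\to\infty$, then $B\to\infty$, then $\epsilon\to0$.*

**Remark 5.1.** Take $\lambda=0$, no controls, equal leverages $K/n\le1/2$, and a bounded linear first stage with $\mathbb C=\|\Pi\|^2$. Then
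$$s^2\asymp1+\mathbb C/K,\qquad \Pi^\top A\Pi\asymp\mathbb C/\sqrt K,\qquad \|A\|_{op}\asymp K^{-1/2},$$
and parts 2 and 3 of Assumption 1 hold for all $K$ and $\mathbb C$. The two rate conditions of Theorem 5.2 reduce to $\mathbb C/\sqrt K\to\infty$, which Mikusheva and Sun (2022) show is necessary for consistent testing.

The alternatives in the theorem are of order $(K+\mathbb C)^{1/2}/\mathbb C$. They satisfy (L1) if $K$ is fixed and (L2) if $K\to\infty$. In the latter case the AR noncentrality $\mu^\top A\mu$ tends to zero. The AR test then has limiting power $\alpha$ for every $\tau$, while the power in Theorem 5.2 tends to one as $|\tau|\to\infty$.

**Remark 5.2.** The power results concern local alternatives and a given weight matrix $A$. The test is randomized, and the theory gives no rate in $n$. We have not run simulations, so the practical choice of $m$ remains to be studied. Like LWZ, we do not cover a number of controls proportional to $n$.

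# Appendix

## A Proof of Theorem 3.1

Let $\nu_i=\pi_i+\sum_{a\le d}(A\,\mathbb Ex_a)_i^2/s_a^2$. Under the null or a local alternative, $\sum_i\nu_i\lesssim1$ and $\max_i\nu_i\to0$.

Put $\bar y_{C,a}=Cx_a/s_a$, a linear function of $V(x)$. Let $F$ be the matrix with $n$ rows obtained by placing side by side all $C\in\mathcal C$ and all $\bar y_{C,a}$. Its row $F_i$ does not involve row $i$ of $x$.

For a split matrix, $(Cx_a)_i=1\{i\in\mathcal I\}\sum_jA_{ij}1\{j\notin\mathcal I\}x_{ja}$. This sum has independent terms and mean $(A\,\mathbb Ex_a)_i/2$. The Marcinkiewicz-Zygmund inequality, applied to it and likewise to $C^\top$ and $A$, gives
$$\|F_i\|_8^2\lesssim\nu_i. \tag{A.1}$$

The vector entries of $V(x)$ have bounded second moments by the same calculation. Given the splits,
$$\mathrm{Var}(q_{C,ab})\lesssim\big(1+\|C\,\mathbb Ex_b\|^2+\|C^\top\mathbb Ex_a\|^2\big)/s_{ab}^2 .$$
The conditional mean of $q_{C,ab}$ is zero or has the form $\mu^\top C'\,\mathbb Ex_{b'}/s_{b'}$ with $C'\in\mathcal C$, which is $O_P(1)$ by (F.1) and (F.2). Hence $\|V(x)\|=O_P(1)$.

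Step (3.1) acts on the summary in closed form. If it uses the split matrix $C'$ and column $c$, possibly a noise column, take $h=\bar y_{C',c}$. Then $h^\top x_1=q_{C',1c}$ and
$$\begin{aligned}y_{C,a}&\leftarrow y_{C,a}+\theta CD_ah,\\ q_{C,ab}&\leftarrow q_{C,ab}+\big\{\theta s_b\,h^\top D_a\bar y_{C,b}+\theta s_a\,h^\top D_b\bar y_{C^\top,a}+\theta^2h^\top D_aCD_bh\big\}/s_{ab}.\end{aligned} \tag{A.2}$$
We have $\|C\|_{op}\le1$ and $\|D_a\|_{op}\lesssim1$. So this map and its first three derivatives are bounded uniformly in $n$ wherever $\|V\|$, $|\gamma|$, and $1/g$ are bounded.

### Step 1: In the Gaussian chain, $1/g=O_P(1)$ at every step

Under the null, each state has the law of $x$ and is independent of the next draws. It is therefore enough to treat the first step. We may assume that $s_c$ is bounded or diverges.

If $s_c\to\infty$, then $h$ is within $o_P(1)$ in norm of the vector with entries $1\{i\in\mathcal I\}(A\Pi_c)_i/(2s_c)$. Assumption 1.3 gives $\|h\|^2\to1/8$ in probability.

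If $s_c$ is bounded, note that $\|C\|_F^2$ has mean $1/4$ and variance $\lesssim\sum_{ij}A_{ij}^4\le\max_i\pi_i$. Also $\mathbb E(\|h\|^2\mid C)\gtrsim\|C\|_F^2$. By Carbery and Wright (2001), a non-negative quadratic polynomial $p$ of a Gaussian vector satisfies $\mathbb P(p\le t\,\mathbb Ep)\le c_0\sqrt t$ for a universal $c_0$. Thus $1/\|h\|^2=O_P(1)$.

Since $g\ge\underline c\|h\|^2$, the claim follows under the null.

Under a local alternative, take $x'$ from Lemma F.3. The claim holds for the chain started from $x'$ by the Cauchy-Schwarz inequality. The coordinates $q_{C,22}$ do not enter the increments in (A.2). By induction over steps, the paths from $x$ and $x'$ differ by $o_P(1)$, apart from a bounded non-random shift of those coordinates. So the claim holds for $x$.

### Step 2: Replace Gaussian rows by the actual rows

Fix $g_0>0$ and a smooth $\chi\ge g_0/2$ with $\chi(g)=g$ for $g\ge g_0$. Modify (A.2) by using $\chi(g)$ in the definition of $\theta$. Compose $\Psi$ with the modified recursion, and multiply by a smooth cutoff in $\|V(x)\|^2+\sum\gamma^2$, where the sum is over steps.

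Given the bootstrap draws, the result is a function of $V(x)$ with uniformly bounded third derivative. By tightness, a wide enough cutoff changes expectations arbitrarily little.

Now replace the rows of $x$ by their Gaussian versions one at a time. Every $C$ has zero diagonal, so $V(x)$ is affine in row $i$. Its linear part is independent of that row and has operator norm $\lesssim\|F_i\|$. Expand around the mean of row $i$. The terms of order at most two have the same expectation for both versions. Bound (A.1) holds for each intermediate matrix, so the total error is
$$\lesssim\sum_i\nu_i^{3/2}\to0 .$$

To remove the modification, apply this conclusion to a product over steps of smooth $[0,1]$-valued functions of $g$ that vanish below $g_0$ and equal one above $2g_0$. By Step 1, for small $g_0$ all values of $g$ are at least $g_0$ with limiting probability close to one, for either distribution of the rows. On that event the modification has no effect.

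Hence the chain (3.1) started from the actual $x$ has $1/g=O_P(1)$ at each step, has a path of norm $O_P(1)$, and matches the Gaussian chain for regular functions.

### Step 3: Bound the effect of using $\hat D_a$

Let $\hat F$ be $F$ computed from $\hat x$, and let $\Delta_a=\hat D_a-D_a$. We show that
$$\|V(\hat x)-V(x)\|=o_P(1),\qquad \|\hat D_a\hat F\|_F=O_P(1),\qquad \|\hat F^\top\Delta_a\hat F\|_F=o_P(1). \tag{A.3}$$

For $a\le d$, the vector $w_a=\hat x_a-x_a=-P_W(x_a-\mathbb Ex_a)$ satisfies $Aw_a=0$ and $\|w_{ia}\|_8^2\lesssim P_{W,ii}$. Lemma F.1 gives the first claim.

By (F.1), $|(Cw_a)_i|\le|(AJw_a)_i|$ for a split matrix with signs $J$. The Khintchine and Minkowski inequalities then give
$$\|\hat F_i-F_i\|_8^2\lesssim\pi_i\max_jP_{W,jj}.$$
The entries of $\hat D_a$ are bounded in $L^4$, so the second claim follows from (A.1) and Hölder's inequality.

For the third, let $\zeta_i=x_{i1}x_{ia}-\mathbb Ex_{i1}x_{ia}$ and $G_i=F_iF_i^\top$, viewing $F_i$ as a column. Since $\max_i|\mu_i|\to0$, we have $\max_i\|\Delta_{a,ii}-\zeta_i\|_4\to0$. Hölder's inequality gives
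$$\mathbb E\Big\|\hat F^\top\Delta_a\hat F-\sum_i\zeta_iG_i\Big\|_F\to0 .$$

Let $G_i^{(j)}$ be $G_i$ with row $j$ of $x$ set to zero. Because $\|F_i-F_i^{(j)}\|_8\lesssim|A_{ij}|$, the Frobenius norm of $G_i-G_i^{(j)}$ has $L^4$ norm $\lesssim|A_{ij}|\sqrt{\nu_i}$.

Let $i\ne j$. The product $\zeta_i\zeta_j\langle G_i^{(j)},G_j\rangle$ has mean zero, because only $\zeta_j$ involves row $j$. Similarly $\zeta_i\zeta_j\langle G_i-G_i^{(j)},G_j^{(i)}\rangle$ has mean zero, because only $\zeta_i$ involves row $i$. Therefore
$$|\mathbb E\zeta_i\zeta_j\langle G_i,G_j\rangle|=|\mathbb E\zeta_i\zeta_j\langle G_i-G_i^{(j)},G_j-G_j^{(i)}\rangle|\lesssim A_{ij}^2\max_l\nu_l .$$
Adding the diagonal terms,
$$\mathbb E\Big\|\sum_i\zeta_iG_i\Big\|_F^2\lesssim\sum_i\nu_i^2+\max_i\nu_i\to0 .$$
This proves (A.3).

### Step 4: Concluding the proof

Run the bootstrap and the chain of Step 2 with the same draws. We show by induction that their summaries differ by $o_P(1)$, and that each column of the bootstrap state is within distance $O_P(1)$ of the corresponding column of $\hat x$. Both statements hold initially.

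Suppose they hold at some state. Every bootstrap vector $\bar y_{C,a}$, including $h$, then has the form $\hat Fw$ with $\|w\|=O_P(1)$. By (A.3), $\|\hat D_bh\|=O_P(1)$, so $C\hat D_bh$ has this form too. Moreover, $C^\top$ is a block of columns of $\hat F$. The third claim in (A.3) therefore shows that
$$h^\top\Delta_a\bar y_{C,b},\qquad h^\top\Delta_aC\hat D_bh,\qquad \|C\Delta_bh\|$$
are all $o_P(1)$.

It follows that the two values of $g$ differ by $o_P(1)$. Since $1/g=O_P(1)$, so do the two values of $\theta$, and then so do all increments in (A.2). The bootstrap columns move by $\theta\hat D_ah$, which has norm $O_P(1)$. This completes the induction. Regular functions are uniformly Lipschitz on balls, so Step 2 gives the theorem. ∎

## B Proof of Theorem 3.2

By Assumption 1, $(\hat x^\top\hat x-\mathbb Ex^\top x)/n=o_P(1)$. The eigenvalues of $\mathbb Ex^\top x/n$ are bounded above and away from zero. Given any subsequence, take a further one along which the following hold:

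- $\hat\rho_a$ and $\hat\sigma_a$ converge in probability to constants, the latter positive.
- $1/s_a$ and $s_a/s_{ab}$ converge, and $\Pi_a^\top A\Pi_b/s_{ab}$ converges in $[-\infty,\infty]$.
- The vectors $\mathcal W^j=(q_{A,ab},\ \bar y_{A,a}^\top\bar y_{A,b})_{a,b\le d}$ of the $B+1$ samples converge jointly in distribution.

By Theorem 3.1 and Lemma 3.1, the limit of $(\mathcal W^0,\dots,\mathcal W^B)$ is exchangeable. For each sample,
$$\hat s_a^2/s_a^2=s_a^{-2}+\|\bar y_{A,a}-\hat\rho_a\bar y_{A,1}/s_a\|^2/\hat\sigma_a^2 .$$
The limit of this ratio is positive. This is clear if $s_a$ is bounded. If $s_a\to\infty$, then $\|\bar y_{A,a}\|\to1$ in probability because $\|y_{A,a}\|=O_P(1)$.

The quantities $S^\top AS$ and $S^\top AT_a/s_a$ are linear in $\mathcal W^j$ with convergent coefficients. So is $T_a^\top AT_b/s_{ab}$, apart from the term $\Pi_a^\top A\Pi_b/(\hat\sigma_a\hat\sigma_bs_{ab})$, which converges in $[-\infty,\infty]$.

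By the continuous mapping theorem, $(f_0,\dots,f_B)$ converges in distribution to an exchangeable vector. The uniform perturbations rule out ties in the limit. So the rank of $f_0$ is asymptotically uniform on $\{1,\dots,B+1\}$. ∎

## C Proofs of Theorems 4.1 and 4.2

We use the operators $\partial_h$ and $\delta$ defined in Appendix E. We also use the following identity. If $N\sim N(0,\Omega)$, with $\Omega$ possibly singular, and $\phi$ is $C^2$ with derivatives of polynomial growth, then for every $z$,
$$\phi(z)-\mathbb E\phi(N)=z^\top r(z)-\mathrm{tr}\{\Omega\nabla r(z)\},\qquad r(z)=\int_0^1\mathbb E\nabla\phi\big(tz+\sqrt{1-t^2}N\big)\,dt. \tag{C.1}$$
It follows by differentiating $\mathbb E\phi(tz+\sqrt{1-t^2}N)$ in $t$ and integrating by parts in $N$.

### Step 1: Reduction to the Gaussian null

The mean squared error does not depend on $B$, so take $B\ge2$. In Theorem 4.1 it equals
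$$\mathbb E\big[\{\varphi(\mathcal Z(\hat x^1))-\bar\varphi(\hat x)\}\{\varphi(\mathcal Z(\hat x^2))-\bar\varphi(\hat x)\}\big].$$
The integrand is a regular function of the path. Indeed, $\mathcal Z$ is linear in $V$, and $\bar\varphi$ is a function of $AT(x)/s$ with three bounded derivatives.

The same holds in Theorem 4.2. There $U^\top(x_a-\Pi_a)=\Lambda^{-1}U^\top y_{A,a}$, so $Y$ is a quadratic polynomial in $V$ with bounded coefficients. By Theorem 3.1 we may work with the Gaussian chain.

For that chain, the error is the expectation of a bounded non-negative function of the starting point. By Lemma F.3, the path comparison in Step 1 of Appendix A, and the Cauchy-Schwarz inequality, its value under a local alternative is at most a constant times the square root of its null value, plus $o(1)$. The shift in $q_{A,22}$ only translates $\varphi$, and the bounds below are unaffected by translations. It remains to prove a null bound of order $1/m$.

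### Step 2: Theorem 4.1

Apply (C.1) to $\varphi(\mathcal Z)$ as a function of $x_1$, with $T=T(x)$ fixed and $\Omega=D_1$. Because the slope is constant, $\sum_a\Sigma_{i,1a}\partial/\partial x_{ia}$ equals $\Sigma_{i,11}\partial/\partial x_{i1}$ at fixed $T$. Hence
$$\varphi(\mathcal Z(x))-\bar\varphi(x)=\delta(h),\qquad h=b_1Ax_1+b_2AT/s+Ap,$$
where
$$b_1=2\int_0^1t\,\mathbb E_N\varphi_1\,dt,\qquad b_2=\int_0^1\mathbb E_N\varphi_2\,dt,\qquad p=2\int_0^1\sqrt{1-t^2}\,\mathbb E_N[\varphi_1N]\,dt .$$
Here $\varphi_1,\varphi_2$ are the partial derivatives of $\varphi$, evaluated at $(x_t^\top Ax_t,\ x_t^\top AT/s)$ with $x_t=tx_1+\sqrt{1-t^2}N$.

These derivatives are bounded. Their gradients in $x$ have norm $\lesssim G+\|AN\|$, with $G$ as in Lemma E.1. Bessel's inequality gives
$$\|\mathbb E_N[Nw^\top]\|_F^2\le\|D_1\|_{op}\,\mathbb E_N\|w\|^2$$
for any random vector $w$. Thus $b_1$, $b_2$, and $\|p\|$ are bounded, and $\|\nabla b_a\|+\|\nabla p\|_F\lesssim G$.

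Substituting $T=x_2-\rho x_1$ puts $h$ in the form required by Lemma E.1. Step (3.1) leaves $T$, and hence $\bar\varphi$, unchanged. The null error is therefore $\|\mathcal K^m\delta(h)\|_2^2\lesssim1/m$. If $\varphi$ depends only on its first argument, $T$ does not appear and the slope plays no role.

### Step 3: In Theorem 4.2, each step changes $R$ by $o_P(1)$

Let $h_1,\dots,h_{k+2}$ and $w_l$ be as in Lemma F.2. Since $H\mathcal V_{00}=\mathcal V_{\cdot0}$, that lemma gives
$$\|\partial_{h_j}R\|_2\to0 . \tag{C.2}$$
By stationarity it suffices to consider the first step, with $h=Cx_c/s_c$. We have $\theta=O_P(1)$ and $\|A_\perp\|_{op}\to0$. So $Y_l$ changes by $\theta\,w_l^\top h+o_P(1)$.

Each $w_l$ is affine in $x$ and has $\mathbb E\|w_l\|^2\lesssim1$. Also $\max_i\|w_{li}\|_4\to0$, by (A.1) and $|U_{ij}|\le\sqrt{\pi_i}/|\Lambda_{jj}|$.

Expand $C$ by (F.1). By (F.2), the terms $JA$ and $JAJ$ contribute $o_P(1)$ to $w_l^\top h$. The term $A_\perp J$ contributes a variable whose second moment is $\lesssim\mathbb E\|A_\perp w_l\|^2\to0$. Thus $w_l^\top h=w_l^\top\bar h+o_P(1)$, where
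$$\bar h=\big\{U\Lambda U^\top(x_c-Jx_c)+A_\perp x_c\big\}/(4s_c).$$
If $c$ is a noise column, then $w_l^\top A_\perp x_c=o_P(1)$ as well, and that term can be dropped. What remains is a combination of the $h_j$ with $O_P(1)$ coefficients. The claim follows from (C.2).

### Step 4: Concluding the proof of Theorem 4.2

Apply (C.1) to $z\mapsto\varphi(R+Hz)$, with $\Omega=\mathcal V_{00}$, at $z=Y_0$. The resulting $r=r(Y_0,R)$ is bounded and has bounded first derivatives. Let $h=\sum_jr_jh_j$. By the product rule, Lemma F.2, and (C.2),
$$\delta(h)=r^\top Y_0-\sum_j\partial_{h_j}r_j=\varphi(Y)-\tilde\varphi(x)+o_{L^2}(1).$$

Now $U=AU\Lambda^{-1}$ and $A_\perp x_a=Ax_a-A\,UU^\top x_a$. Moreover, $\|U^\top x_a\|/s_a+\|\nabla Y\|_F\lesssim G$ and $\|UU^\top\|_F=\sqrt k$. So Lemma E.1 applies to $h$, and
$$\limsup_n\|\mathcal K^m\{\varphi(Y)-\tilde\varphi\}\|_2^2\lesssim1/m .$$
By Step 3, the bounded function $\tilde\varphi$ changes by $o_P(1)$ over $2m$ steps. This gives the null bound. ∎

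## D Proofs of Theorems 5.1 and 5.2

**Theorem 5.1.** The Gaussian chain does not move $T(x)$, and $\hat\rho_2-\rho=o_P(1)$. Consider the tight, data-measurable vector
$$w=\big(\{T(\hat x)^\top AT(\hat x)-\Pi^\top A\Pi\}/s,\ \|AT(\hat x)\|^2/s^2\big).$$
By Theorem 3.1 and the formulas in Appendix B, the statistic of sample $j$ equals a fixed continuous function of $(\mathcal Z^j,w)$ up to $o_P(1)$. Here $\mathcal Z^j$ is the value of $\mathcal Z$ on that sample. The same representation holds for the oracle test.

After averaging over the tie-breaking draws, the rejection indicator becomes a bounded continuous function of $(w,\mathcal Z^0,\dots,\mathcal Z^B)$. Under the oracle test this vector is tight. By a cutoff and the Stone-Weierstrass theorem, it suffices to compare expectations of products
$$\phi_0(w,\mathcal Z^0)\prod_{j\ge1}\varphi_j(\mathcal Z^j)$$
with smooth, compactly supported factors. In both tests the samples $j\ge1$ are conditionally independent. Applying Theorem 4.1 to each factor proves the result. ∎

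**Theorem 5.2.** The map $x\mapsto\|A(x_2-\bar\rho x_1)\|/s$ has Lipschitz constant $\lesssim\|A\|_{op}/s\to0$. In the Gaussian chain it therefore concentrates, and each step changes it by $o_P(1)$. By Theorem 3.1, $\hat s_2/s$ has the same positive constant limit on every sample. Also $\kappa\to\infty$ on every sample. Thus $f_{CLR}=c_1L^2+o_P(1)$ for a constant $c_1>0$.

For Gaussian data, $L$ is a quadratic polynomial whose quadratic part has vanishing operator norm. Its mean divided by $\sigma_L$ tends to $\tau$. Its variance is $\sigma_L^2+o(1)$, because $\|A\mu\|/s\to0$. Diagonalizing shows that $L/\sigma_L$ converges in distribution to $N(\tau,1)$. Theorem 3.1 extends this to $L(\hat x)$.

Next, $L$ is linear in $Y_0$ up to $o_P(1)$ on every sample. This is exact if $k=0$. If $k\ge1$, then $s\to\infty$ and
$$L=(U^\top A\Pi/s)^\top U^\top x_1+(x_1^\top A_\perp x_2-e_{12})/s+O_P(1/s).$$

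Under the conditional distribution in Theorem 4.2, $Y_0$ is redrawn as $(I-\mathcal V_{00}\mathcal V_{00}^+)Y_0+N$. The first term is $o_P(1)$ under the Gaussian null, and hence under the alternative by Lemma F.3 and Theorem 3.1.

The product argument above now shows that, as $n\to\infty$ and then $m\to\infty$, the bootstrap values of $L/\sigma_L$ become i.i.d. standard normal and independent of $L(\hat x)$. Letting $B\to\infty$ and $\epsilon\to0$ gives the two-sided normal test. ∎

## E A Mixing Inequality

In this section $x$ is Gaussian and the null holds. For a field $h(x)\in\mathbb R^n$, define
$$\partial_h=\sum_{i,a}h_i\Sigma_{i,1a}\frac{\partial}{\partial x_{ia}},\qquad \delta(h)=h^\top x_1-\sum_{i,a}\Sigma_{i,1a}\frac{\partial h_i}{\partial x_{ia}} .$$
For a scalar function $b$, the product rule gives $\delta(bh)=b\,\delta(h)-\partial_hb$. Gaussian integration by parts gives $\mathbb E[b\,\delta(h)]=\mathbb E\,\partial_hb$.

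**Lemma E.1.** *Suppose Assumption 1 holds, and let $G=1+\sum_{a\le d}\|Ax_a\|/s_a$. Let*
$$h=\sum_{a\le d}b_a(x)\,Ax_a/s_a+Ap(x),$$
*where $b_a$ and $p$ are $C^1$ and $|b_a|+\|\nabla b_a\|+\|p\|+\|\nabla p\|_F\le MG^2$. Then*
$$\|\mathcal K^m\delta(h)\|_2\le c_2M/\sqrt m,$$
*where $c_2$ depends only on $d$, $\underline c$, and $\bar c$.*

*Proof.* For $\omega=(\mathcal I,c,\xi)$, let $(b_\omega,h_\omega)=(b_c,\ Cx_c/s_c)$ if $c\ge1$, and $(b_\omega,h_\omega)=(\xi^\top p,\ C\xi)$ if $c=0$. Since $\mathbb EC=A/4$, we have $h=4(d+1)\mathbb E_\omega[b_\omega h_\omega]$. Hence
$$\delta(h)=\mathbb E_\omega\psi_\omega,\qquad \psi_\omega=4(d+1)\{b_\omega h_\omega^\top x_1-\partial_{h_\omega}b_\omega\}.$$
On the line along which $\mathcal K_\omega$ redraws the standard normal coordinate $t$, the term in braces equals $\sqrt g\,(tb_\omega-\partial b_\omega/\partial t)$. This has mean zero in $t$, so $\mathcal K_\omega\psi_\omega=0$.

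Next we bound $\psi_\omega$. The moments of $G$ of each fixed order are bounded, since $Ax_a/s_a$ is Gaussian with bounded second moment. By (A.1) for a single split, $\|h_\omega\|$ and $h_\omega^\top x_1=t\sqrt g$ have bounded eighth moments. This handles $c\ge1$, and also the first term when $c=0$.

For the remaining term, $\partial_{h_\omega}b_\omega=\xi^\top\mathcal JC\xi$ with $\mathcal J=\sum_a(\partial p/\partial x_a)D_a$, and
$$\mathbb E_\xi(\xi^\top\mathcal JC\xi)^2\le3\|\mathcal J\|_F^2\|C\|_F^2\lesssim M^2G^4 .$$
Therefore $\mathbb E_\omega\|\psi_\omega\|_2^2\lesssim M^2$.

Each $\mathcal K_\omega$ is an orthogonal projection. So for any $\Theta\in L^2$,
$$\langle\delta(h),\Theta\rangle=\mathbb E_\omega\langle\psi_\omega,(1-\mathcal K_\omega)\Theta\rangle\lesssim M\langle\Theta,(1-\mathcal K)\Theta\rangle^{1/2}.$$
Take $\Theta=\mathcal K^{2m}\delta(h)$. The spectrum of $\mathcal K$ lies in $[0,1]$, where $z^{2m}(1-z)\le1/(2m+1)$. Hence
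$$\|\mathcal K^m\delta(h)\|_2^2\lesssim M\,\|\mathcal K^m\delta(h)\|_2/\sqrt{2m+1}.$$
No constant in this proof depends on $m$. ∎

## F Additional Lemmas

Let $J$ be diagonal, with $J_{ii}=1$ for $i\in\mathcal I$ and $J_{ii}=-1$ otherwise. Then
$$4C=(I_n+J)A(I_n-J)=A+JA-AJ-JAJ, \tag{F.1}$$
and $C^\top$ is obtained by replacing $J$ with $-J$. For fixed vectors $w$ and $z$, averaging over the signs gives
$$\mathbb E\|AJw\|^2=\sum_i\pi_iw_i^2,\qquad \mathbb E(w^\top Jz)^2=\sum_iw_i^2z_i^2,\qquad \mathbb E(w^\top JAJz)^2\le2\sum_{i,j}A_{ij}^2w_i^2z_j^2 . \tag{F.2}$$

**Lemma F.1.** *Under the conditions of Theorem 3.1, let $w_a$ be random vectors, independent of the splits, with*
$$\max_i\|w_{ia}\|_4+\sum_i\|(Aw_a)_i\|_4^2\to0 .$$
*Adding $w_a$ to each column $x_a$ changes every $y_{C,a}$ by $o_P(1)$. For a split matrix or its transpose, it changes $q_{C,ab}$ by one quarter of the change in $q_{A,ab}$, plus $o_P(1)$.*

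*Proof.* The first claim follows from $\|Cw_a\|\le\|Aw_a\|+\|AJw_a\|$ and (F.2). For the second, let $z$ be $x_b$ or $w_b$. By (A.1), $\max_i\|z_i\|_4\lesssim1$ and $\sum_i\|(Az)_i\|_4^2\lesssim s_b^2$. Then (F.1), (F.2), and the Cauchy-Schwarz inequality give
$$\mathbb E\{w_a^\top(C-A/4)z\}^2\lesssim s_b^2\max_i\|w_{ia}\|_4^2+\sum_i\|(Aw_a)_i\|_4^2=o(s_b^2).$$
The same bound holds for $C^\top$. These cover all terms in the change of $q_{C,ab}$. ∎

**Lemma F.2.** *Let $d=2$, and suppose Assumptions 1 and 2 and the Gaussian null hold. Let $h_1,\dots,h_{k+2}$ be the columns of $U$, followed by $A_\perp x_1$ and $A_\perp x_2/s$. Let $w_l=\sum_aD_a\nabla_{x_a}Y_l$, so that $\partial_hY_l=w_l^\top h$ for each coordinate $Y_l$. Then $\delta(h_j)=Y_{0,j}$ and*
$$\|\partial_{h_j}Y-\mathrm{Cov}(Y,Y_{0,j})\|_2\to0 .$$

*Proof.* The first claim follows from the definition of $\delta$. Integration by parts then gives $\mathbb E\,\partial_{h_j}Y=\mathrm{Cov}(Y,Y_{0,j})$.

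Each $w_l$ is a combination of the vectors $D_ah_{j'}$ with bounded coefficients. Each $h_j$ is affine in $x$, has Lipschitz constant at most $\|A_\perp\|_{op}$, and has bounded second moment. So the gradient of $w_l^\top h_j$ has $L^2$ norm $\lesssim\|A_\perp\|_{op}$. The Gaussian Poincaré inequality shows that its variance tends to zero. ∎

**Lemma F.3.** *Let $d=2$, and let $x$ be Gaussian under a local alternative satisfying Assumption 1. There is a matrix $x'$, a function of $x$, with two properties.*

1. *Its density with respect to the Gaussian null law has bounded second moment.*
2. *$V(x)=V(x')+\varsigma_n+o_P(1)$, where $\varsigma_n$ is non-random, bounded, and zero outside the coordinates $q_{C,22}$.*

*Proof.* Under (L1), take $x'=x$. The second moment of the density is $\exp\{\sum_i\mu_i^2(\Sigma_i^{-1})_{11}\}$, which is bounded.

Under (L2), let $x^0$ be $x$ with $\mu$ subtracted from its first column. It has the null law, and Assumption 2 holds with $k=0$. Adding $\mu$ back changes $Y_0=(q_{A,11},q_{A,12})$ by $\varkappa+o_P(1)$, where
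$$\varkappa=(\mu^\top A\mu,\ \mu^\top A\Pi/s)$$
is bounded. It leaves $q_{A,22}$ unchanged.

Let $\mathcal V_n$ be the null covariance of $Y_0$. The linear and quadratic parts of $\vartheta^\top Y_0$ in the errors are uncorrelated, and $\Sigma_i\succeq\underline cI_2$. Hence
$$\vartheta^\top\mathcal V_n\vartheta\gtrsim\vartheta_1^2+\vartheta_2^2/s^2+\vartheta_2^2\|A\Pi\|^2/s^2=\|\vartheta\|^2 . \tag{F.3}$$
This bound uses only Assumption 1. In particular, $\vartheta=\mathcal V_n^{-1}\varkappa$ is bounded. Define
$$h=\vartheta_1Ax_1^0+\vartheta_2Ax_2^0/s,\qquad x_a'=x_a^0+D_ah .$$

The matrix $x'$ is Gaussian. Its mean differs from the null mean by a vector of bounded norm. Its covariance differs from the null covariance by a matrix with bounded Frobenius norm and vanishing operator norm. After whitening and diagonalizing, the second moment of the density is
$$\prod_j(1-\lambda_j^2)^{-1/2}\exp\{b_j^2/(1-\lambda_j)\},$$
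with $\sum_j(\lambda_j^2+b_j^2)$ bounded and $\max_j|\lambda_j|\to0$. This proves property 1 for large $n$.

By Lemma F.2, passing from $x^0$ to $x'$ changes $Y_0$ by $\mathcal V_n\vartheta+o_P(1)=\varkappa+o_P(1)$. It changes $q_{A,22}$ by a bounded constant plus $o_P(1)$. The terms quadratic in $h$ vanish because $\|A\|_{op}\to0$.

Both perturbations, $\mu$ and $D_ah$, satisfy the hypothesis of Lemma F.1. For $D_ah$, use (A.1) and the Gaussian bound
$$\sum_i\|(AD_ah)_i\|_4^2\lesssim\mathbb E\|AD_ah\|^2\lesssim\|A\|_{op}^2 .$$
In particular, both change the coordinates $q_{A,ab}$ that involve a noise column by $o_P(1)$. Lemma F.1 extends the comparison to all remaining coordinates of $V$, which proves property 2. ∎
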